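\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Toric Einstein metrics without the Calabi-Yau condition]
{Toric Einstein metrics without the Calabi-Yau condition and Einstein
connected sums of products of spheres}
\author{Claude}
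\date{Autonomous unpublished manuscript}


\begin{abstract}
The normal vectors of the moment cone of a toric Sasaki-Einstein
$5$-manifold lie in an affine plane. We show that this condition can be
dropped if one asks only for an Einstein metric: for any number of vectors
there is an open set of configurations whose manifolds carry toric Einstein
metrics of positive scalar curvature. The construction works in every
dimension $n\ge5$. It follows that every closed simply connected
$5$-manifold with torsion free homology, spin or not, admits an Einstein
metric. For all $n\ge6$ and $k\ge1$ we obtain infinitely many Einstein
metrics on the connected sum of $k$ copies of $S^2\times S^{n-2}$ and $k+1$
copies of $S^3\times S^{n-3}$, and on its non-spin companion. In particular
the Betti numbers of simply connected Einstein $6$-manifolds of positive
scalar curvature are unbounded.
\end{abstract}

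\keywords{Einstein metric, torus action, Sasaki-Einstein manifold,
Gibbons-Hawking metric}
\subjclass{Primary 53C25, Secondary 53C21, 57S12}

\maketitle

\section{Introduction}

Einstein manifolds of positive scalar curvature with complicated topology
have so far come from K\"ahler geometry and its relatives, and they inherit
the restrictions of these geometries. The toric case shows this clearly. A
closed simply connected $5$-manifold with an effective action of $T^3$ is
described by a polygon, which is the orbit space, and a vector $v_i\in\Z^3$
for each edge, which generates the circle collapsing over that edge. Futaki,
Ono and Wang \cite{FOW} proved that a Sasaki-Einstein metric exists if the
$v_i$ are the normal vectors of the moment cone of a toric Sasaki manifold and
\begin{equation}\label{CY}
(\gamma,v_i)=-1\quad\text{for all $i$ and some }\gamma .
\end{equation}
This is the Calabi-Yau condition on the K\"ahler cone, and no toric
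Sasaki-Einstein metric exists without it. For $k+3$ vectors it is a condition
of codimension $k$, and it forces the manifold to be spin.

In this paper we show that (\ref{CY}) is not required by the Einstein
equation, and that the method which removes it also applies in even
dimensions. Fix $n\ge5$ and $k\ge1$. We call a tuple $v=(v_0,\dots,v_{k+2})$
of vectors in $\R^3$ {\it regular} if it generates a lattice of rank three and
any two cyclically consecutive vectors are part of a basis of this lattice. A
regular tuple defines a closed simply connected $n$-manifold $M(v)$ with an
action of $T^3$. For $n=5$ it is the toric manifold just described. For
$n\ge6$ the polygon has one more edge, over which a sphere $S^{n-5}$
collapses; see section 2. Our first result is the following.

\begin{theorem}\label{thm1}
For every $n\ge5$ and $k\ge1$ there is a non-empty open subset
$\mathcal C\subset(\R^3)^{k+3}$, invariant under $GL(3,\R)$, such that $M(v)$
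has a $T^3$-invariant Einstein metric of positive scalar curvature for every
regular $v\in\mathcal C$.
\end{theorem}

The openness of $\mathcal C$ is what guarantees that it contains regular
tuples, and it allows us to prescribe the topology. Put
\[
M_{5,k}=\#k\,(S^2\times S^3),\qquad
M_{n,k}=\#k\,(S^2\times S^{n-2})\ \#\,(k+1)(S^3\times S^{n-3})\quad(n\ge6).
\]
Let $M'_{n,k}$ be the non-spin manifold obtained from $M_{n,k}$ by replacing
one summand $S^2\times S^{n-2}$ with the non-trivial linear $S^{n-2}$-bundle
over $S^2$.

\begin{theorem}\label{thm2}
For every $n\ge5$ and $k\ge1$, each of $M_{n,k}$ and $M'_{n,k}$ carries a
sequence of Einstein metrics $g_j$ with $\Ric(g_j)=g_j$, with uniformly bounded
curvature and with volume tending to zero. In particular each of them has
infinitely many pairwise non-homothetic Einstein metrics.
\end{theorem}

\begin{corollary}\label{cor}
The following manifolds admit Einstein metrics of positive scalar curvature:
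\begin{enumerate}
\item every closed simply connected $5$-manifold with torsion free homology;
\item every closed simply connected $6$-manifold with an effective smooth
action of $T^4$.
\end{enumerate}
In particular there are simply connected Einstein $6$-manifolds of positive
scalar curvature with arbitrarily large second and third Betti numbers.
\end{corollary}

The spin manifolds $M_{5,k}$ were known to be Sasaki-Einstein by the work of
Boyer, Galicki, Nakamaye and Koll\'ar (see \cite{BG}, \cite{Kol}), and toric
Sasaki-Einstein metrics on them are given in \cite{CFO}. On $M'_{5,1}$ there
are the explicit metrics of Hashimoto, Sakaguchi and Yasui \cite{HSY}. We know
of no earlier Einstein metric on $M'_{5,k}$ with $k\ge2$, or on any of the even
dimensional manifolds of Theorem \ref{thm2}. Sasakian methods cannot reach
them. These methods are now governed by K-stability \cite{CS} and produce
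connected sums of products of spheres in other dimensions as well, most
recently of $S^3\times S^4$ \cite{JKPW}, but a simply connected
Sasaki-Einstein manifold is odd dimensional and spin.

In dimension six, the simply connected examples of positive scalar curvature
that we know from the literature, among them the K\"ahler-Einstein Fano
threefolds and the metrics of B\"ohm \cite{Boh}, have only finitely many
diffeomorphism types. In dimension five and in all dimensions $\ge7$, unbounded
Betti numbers were known from the $M_{5,k}$ and their products with spheres.
For the weaker problem of positive Ricci curvature on such connected sums see
\cite{SY} and \cite{CG}. We do not determine the set of all $v$ for which
$M(v)$ has an invariant Einstein metric, and our results say nothing about
$5$-manifolds with torsion in their homology.

The proof starts from $S^5$ or $S^3\times S^{n-3}$, divided by a cyclic group
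so as to create $A_k$ singularities in codimension four. We resolve these by
Gibbons-Hawking spaces. Such a gluing is obstructed, as Biquard \cite{Biq}
discovered in dimension four (see also \cite{MV}, \cite{Oz}), and our
Lyapunov-Schmidt reduction follows his scheme. The obstruction does not vanish
in our case. We cancel it by moving the vectors $v_i$, which amounts to
introducing cone angles along the exceptional spheres. That cone angles can do
this is familiar for K\"ahler-Einstein metrics, and the balance between cone
angles and edge lengths is central to the work of Li and Sun \cite{LS} on
toric Ricci-flat $4$-manifolds. Finally the cone angles are removed by
choosing a different lattice in the Lie algebra of the torus. For explicit
metrics this device goes back to \cite{WZ}, \cite{GMSW}, \cite{HSY} and
\cite{CLPP}. What is new here is that the gluing can be done for an open set
of $v$, with no explicit solution and no K\"ahler structure, so that a
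suitable lattice always exists.

The plan of the paper is as follows. In section 2 we determine the
diffeomorphism type of $M(v)$. Section 3 collects what we need about
Gibbons-Hawking spaces, and in section 4 we glue them into the model spaces.
In section 5 we show that a change of $v$ is a smooth perturbation of the
Einstein equation on a fixed manifold. In section 6 we solve the equation
modulo a $k$-dimensional obstruction, which is computed in section 7. The
results above are proved in section 8, using an arithmetic lemma from the
Appendix.

\section{Toric data and their manifolds}

We fix $n\ge5$ and $k\ge1$ throughout. Let $\ft=\R^3$, with basis
$e_1,e_2,e_3$. Let $P$ be a compact convex polygon whose edges, in cyclic
order, are $E_0,\dots,E_{k+2}$ if $n=5$ and $E_0,\dots,E_{k+2},E_*$ if $n\ge6$.
Its interior is denoted by $P^\circ$. Let $F$ be a point if $n=5$ and the
sphere $S^{n-5}$ if $n\ge6$.

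\begin{definition}
A toric datum is a tuple $v=(v_0,\dots,v_{k+2})\in\ft^{k+3}$. It is regular if
the $v_i$ generate a lattice $L$ of rank three and each pair $v_i,v_{i+1}$,
with indices modulo $k+3$, is part of a basis of $L$.
\end{definition}

For regular $v$ put $T=\ft/2\pi L$. Let $X(v)$ be the quotient of $P\times T$
in which the circle generated by $v_i$ is collapsed over $E_i$. It is a compact
$5$-manifold, with boundary lying over $E_*$ if $n\ge6$. We shall give it a
smooth structure in section 5; the next proposition holds for any smooth
structure. For $n=5$ put $M(v)=X(v)$. For $n\ge6$ take a smooth invariant
defining function $\lambda\ge0$ of $\p X(v)$ and put
\[
M(v)=\{(q,w)\in X(v)\times\R^{n-4}\ |\ |w|^2=\lambda(q)\}.
\]
In both cases $M(v)$ contains $P^\circ\times T\times F$ as a dense open set,
the {\it principal part}. An element $U\in GL(\ft)$ identifies $M(v)$ with
$M(Uv)$.

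\begin{proposition}\label{top}
Let $v$ be regular. If there is a homomorphism $L\to\Z/2$ taking the value $1$
on every $v_i$, then $M(v)$ is diffeomorphic to $M_{n,k}$. Otherwise it is
diffeomorphic to $M'_{n,k}$.
\end{proposition}

\begin{proof}
Write $X=X(v)$. Let $l_i$ be an affine function which is positive on $P^\circ$
and vanishes on $E_i$, and put
\[
Z=\{(p,z)\in P\times\C^{k+3}\ |\ |z_i|^2=l_i(p),\ 0\le i\le k+2\}.
\]
By regularity the kernel $K$ of the map $T^{k+3}\to T$ defined by $v$ is a
$k$-torus acting freely on $Z$, and $Z/K$ is homeomorphic to $X$. Up to
homotopy, $Z$ is the moment-angle complex of a cycle ($n=5$) or of a path
($n\ge6$), and so it is $2$-connected (\cite[Chapter 4]{BP}). Hence $X$ is
simply connected and
\[
H_2(X;\Z)=\pi_1(K)=\ker(\Z^{k+3}\to L)\cong\Z^k .
\]
Since $Z$ is cut out transversally by invariant functions, the tangent bundle
of $Z/K$ is stably the sum of the line bundles associated with the coordinates
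$z_i$. So $w_2(X)$, which is a topological invariant, is the restriction to
this kernel of $(m_i)\mapsto\sum m_i \bmod 2$. It vanishes exactly when this
homomorphism factors through $L$.

By the theorem of Smale and Barden \cite{Sm}, \cite{Bar}, a closed simply
connected $5$-manifold with $H_2\cong\Z^k$ is $M_{5,k}$ if it is spin and
$M'_{5,k}$ if it is not. This settles the case $n=5$.

Let $n\ge6$. There is a deformation retraction of $P$ onto
$E_1\cup\dots\cup E_{k+1}$ which moves $E_0$ and $E_{k+2}$ within themselves.
It lifts to a deformation retraction of $X$ onto a $3$-dimensional complex.
Thus $H_3(X)$ is free, and its rank is $k+1$ because $T$ has no fixed point and
so $\chi(X)=0$. By the theorems of Hurewicz and Whitehead, $X$ is homotopy
equivalent to a wedge of $k$ copies of $S^2$ and $k+1$ copies of $S^3$. We
choose the $2$-spheres so that $w_2$ is non-zero on at most one of them.

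The $(n+1)$-manifold $W=\{|w|^2\le\lambda\}$ retracts onto $X$ and has boundary
$M(v)$. This boundary is simply connected: the complement of the principal
part has codimension at least two, and all loops in $T\times F$ are
contractible in $M(v)$. As $n+1\ge7$, the spheres can be embedded disjointly
in $W$. Let $W_0\subset W$ be the boundary connected sum of their tubular
neighborhoods. The closure of $W\setminus W_0$ is a simply connected
$h$-cobordism, so $M(v)\cong\p W_0$. Vector bundles over $S^3$ are trivial,
and those of rank at least three over $S^2$ are classified by $w_2$. This
gives the assertion.
\end{proof}

\section{Gibbons-Hawking spaces}

Let $\fa=\{(a_0,\dots,a_k)\in\R^{k+1}\ |\ \sum a_i=0\}$, with the Euclidean
inner product. Put $a^0_i=i-k/2$, and let $\mathcal A\subset\fa$ be the closed
ball of radius $1/4$ about $a^0$. For $a\in\mathcal A$ we have
$a_0<\dots<a_k$. Put $p_i=(0,0,a_i)\in\R^3$ and
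\[
V=\sum_{i=0}^k\frac1{2|x-p_i|},\qquad
\eta=d\tau-\frac12\sum_{i=0}^k\frac{x_3-a_i}{|x-p_i|}\,d\psi,\qquad
g_a=V\,|dx|^2+V^{-1}\eta^2 ,
\]
where $\psi$ is the angle about the $x_3$-axis and $\tau$ is the angle of a
circle fibre. Then $d\eta=-*dV$, and $g_a$ is the complete hyperk\"ahler metric
of Gibbons and Hawking \cite{GH} on the minimal resolution $Y$ of
$\C^2/\Gamma$, $\Gamma=\Z_{k+1}\subset SU(2)$. It is invariant under the torus
$T^2$ generated by $\p_\tau,\p_\psi$ and under the involution
$\sigma:(\tau,\psi)\mapsto(-\tau,-\psi)$.

The points $p_i$ divide the axis into $k+2$ intervals. Over the $j$-th one,
$0\le j\le k+1$, the Killing field
\[
u_j=\p_\psi+\Big(j-\frac{k+1}2\Big)\p_\tau
\]
vanishes and rotates the normal planes with unit speed. For $1\le j\le k$ its
zero set is a sphere $C_j$ lying over $[p_{j-1},p_j]$.

If all $p_i$ are replaced by $0$ we get the flat metric $g_0$ on $\C^2/\Gamma$,
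whose radius $r$ satisfies $r^2=2(k+1)|x|$ and whose coordinate rotations are
$\p_{\theta_1}=u_0$ and $\p_{\theta_2}=u_{k+1}$. This identifies the end of $Y$
with that of $\C^2/\Gamma$. Since $\sum a_i=0$,
\begin{equation}\label{ALE}
K_a:=g_a-g_0\quad\text{satisfies}\quad|\nabla^jK_a|\le C_jr^{-4-j}.
\end{equation}
We identify the spaces for different $a$ by rotation invariant, compactly
supported diffeomorphisms of $\R^3$ which are translations near the $p_i$,
leaving $\tau$ and $\psi$ unchanged. Then $g_a$ is a smooth family of invariant
metrics on one manifold $Y$.

The forms $\omega_i^\pm=\eta\wedge dx_i\pm V*dx_i$ span the self-dual and the
anti-self-dual forms, and the $\omega_i^+$ are parallel. Let $J$ be the complex
structure of $\omega_3^+$. In the orthonormal frame $f_0,\dots,f_3$ dual to
$V^{-1/2}\eta,V^{1/2}dx_i$ we have $Jf_0=f_3$ and $Jf_1=f_2$. For $c\in\fa$ put
\[
q_c=\frac1V\sum_{i=0}^k\frac{c_i}{2|x-p_i|},\qquad
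\Omega_c=\sum_{i=1}^3\frac{\p q_c}{\p x_i}\,\omega_i^-,\qquad
o_c=\Omega_c(\,\cdot\,,J\,\cdot\,).
\]
The form $\Omega_c$ is closed because $Vq_c$ is harmonic. It is bounded, and
hence smooth, near the $p_i$. Therefore $o_c$ is a symmetric, trace free and
divergence free tensor, invariant under $T^2$ and $\sigma$.

\begin{lemma}\label{oc}
Let $\tr_N$ be the trace over the normal plane of $C_j$, and let
$\Pi=dr^2+(Jdr)^2$. Then
\begin{align}
\int_{C_j}\tr_No_c&=-4\pi(c_j-c_{j-1}),\label{period}\\
o_c&=-4(k+1)\la a,c\ra\,r^{-4}(2\Pi-g_0)+O(r^{-6}),\label{asym}
\end{align}
with the corresponding estimates for derivatives.
\end{lemma}

\begin{proof}
The tangent plane of $C_j$ is spanned by $f_0,f_3$, its area form is
$\eta\wedge dx_3$, and $\tr_No_c=-2\,\p q_c/\p x_3$. Since $q_c(p_i)=c_i$ we get
(\ref{period}).

At infinity $q_c=mx_3|x|^{-2}+O(|x|^{-2})$ with $m=\la a,c\ra/(k+1)$. With
$\nu=x/|x|$ we have
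\[
\frac{\p q_c}{\p x_i}=\frac m{|x|^2}(\delta_{i3}-2\nu_i\nu_3)+O(|x|^{-3}),
\qquad \omega_i^-(\p_r,J\p_r)=2\nu_i\nu_3-\delta_{i3}
\]
in the flat metric. So the leading term of $o_c$ has eigenvalues
$\pm m|x|^{-2}$, each on a complex line, and it takes the value $-m|x|^{-2}$ on
$(\p_r,\p_r)$. It is therefore $-m|x|^{-2}(2\Pi-g_0)$, which is (\ref{asym}).
\end{proof}

For an Einstein metric we write $\mathcal L=\nabla^*\nabla-2\mathring R$ for
the Einstein operator on symmetric $2$-tensors \cite[Chapter 12]{Bes}. The
following is essentially known; compare \cite{Biq}.

\begin{lemma}\label{kerY}
Let $h$ be a symmetric $2$-tensor on $Y\times\R^{n-4}$, invariant under $T^2$
and under translations, with $|h|=O(r^{-1})$. Then $\mathcal Lh=0$ if and only
if $h=o_c$ for some $c\in\fa$.
\end{lemma}

\begin{proof}
The operator preserves the decomposition of $h$ into its trace free part along
$Y$ and the remaining components. The latter are functions and $1$-forms on
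$Y$ on which $\mathcal L=\nabla^*\nabla$, so if $\mathcal Lh=0$ they vanish by
the maximum principle. The trace free part is $\sum_i\Omega_i(\cdot,J_i\cdot)$,
where the $J_i$ are the three parallel complex structures and the $\Omega_i$
are anti-self-dual. On it $\mathcal L$ acts as the Hodge Laplacian on each
$\Omega_i$. In particular $\mathcal Lo_c=0$.

By (\ref{ALE}), a harmonic form $\Omega=O(r^{-1})$ has an expansion
$r^{-2}\Omega_\infty+O(r^{-3})$ with $\Omega_\infty$ constant. Integration by
parts then gives $d\Omega=0$. This forces $\Omega_\infty=0$, so $\Omega\in L^2$.
The space of $L^2$ harmonic $2$-forms on $Y$ has dimension $b_2(Y)=k$
(\cite{HHM}), so by (\ref{period}) it consists of the $\Omega_c$. All of these
are $T^2$-invariant, while $\p_\psi$ rotates $J_1,J_2$ and fixes $J_3=J$. Thus
the invariance of $h$ means that $\Omega_1=\Omega_2=0$.
\end{proof}

\section{The model spaces and their resolutions}

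For $n=5$ let $B\subset\C^3$ be the unit sphere, and put $\Lambda=4$. For
$n\ge6$ put $\kappa=2/(n-4)$, $\Lambda=2$ and
\[
B=\{(z,w)\in\C^3\times\R^{n-4}\ |\ |z_1|^2+|z_3|^2=1,\
|z_2|^2+|w|^2=\kappa^{-1}\}=S^3\times S^{n-3}.
\]
In both cases the induced metric satisfies $\Ric(g_B)=\Lambda g_B$. Let
$e_i\in\ft$ rotate $z_i$. Let $G$ be the group generated by these rotations, by
the conjugation $\sigma:z\mapsto\bar z$, and for $n\ge6$ by $O(n-4)$ acting on
$w$. From now on {\it invariant} means $G$-invariant.

\begin{lemma}\label{kerB}
On $B$, the operator $\mathcal L$ has no kernel, and $\nabla^*\nabla-\Lambda$
has no kernel on invariant $1$-forms.
\end{lemma}

\begin{proof}
First, $2\Lambda$ is not an eigenvalue of the Laplacian on functions. On $S^5$
the eigenvalues are $0,5,12,\dots$. On $S^3$ they are $0,3,8,\dots$, and on the
factor $S^{n-3}$ they are $0$, a number in $(2,3]$, and numbers greater than
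$4$. No sum of one from each of the last two lists equals $4$.

On a function times the metric of a factor, $\mathcal L$ acts as
$\nabla^*\nabla-2\Lambda$. On trace free tensors tangent to a factor of
curvature $\kappa'$ it acts as $\nabla^*\nabla+2\kappa'$. On mixed tensors it
acts as $\nabla^*\nabla$, and there are no parallel ones. This proves the first
assertion.

If $\nabla^*\nabla\xi=\Lambda\xi$, then $\dv\xi$ is an eigenfunction with
eigenvalue $2\Lambda$ and so vanishes. By the Bochner formula $\xi$ is then dual
to a Killing field. The Killing fields commuting with the rotations and with
$O(n-4)$ are those in $\ft$, and $\sigma$ changes their sign.
\end{proof}

Let $S=\{z_1=z_2=0\}=S^1\times F$, with induced metric $g_S=d\varphi^2+g_F$.
Near $S$ we use polar coordinates $r_1,\theta_1,r_2,\theta_2$ on the normal
space $\C^2$, with $r^2=r_1^2+r_2^2\le1$. For $n=5$ and $n\ge6$ respectively,
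\begin{align*}
g_B&=dr^2+\sin^2r\;g_{S^3}+\cos^2r\,d\varphi^2,\\
g_B&=dr_1^2+\sin^2r_1\,d\theta_1^2+\cos^2r_1\,d\varphi^2
+dr_2^2+\kappa^{-1}\sin^2(\sqrt\kappa r_2)\,d\theta_2^2
+\cos^2(\sqrt\kappa r_2)\,g_F .
\end{align*}
Hence $g_B=g_0+g_S+H+O(r^4)$, where
\begin{equation}\label{H}
H=\begin{cases}
-\frac13r^2(g_0-dr^2)-r^2d\varphi^2&(n=5),\\[2pt]
-\frac13(r_1^4\,d\theta_1^2+\kappa r_2^4\,d\theta_2^2)
-r_1^2\,d\varphi^2-\kappa r_2^2\,g_F&(n\ge6).
\end{cases}
\end{equation}

The group $\Gamma$ acts on $B$ through $(z_1,z_2)$, freely outside $S$. Let $N$
be the closed manifold obtained from $B/\Gamma$ by replacing a neighborhood of
$S$ with a part of $Y\times S$. The group $G$ acts on it, and $N=M(u)$ for the
regular datum
\[
u_j=\frac{(k+1-j)e_1+je_2}{k+1}\quad(0\le j\le k+1),\qquad u_{k+2}=e_3 .
\]

We work at the scale of $Y$. Let $\ep>0$ be small and rescale the normal
coordinates by $\ep^{-1}$. Then for $r\le\ep^{-1}$
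\[
\ep^{-2}g_B=g_*+H_\ep,\qquad g_*=g_0+\ep^{-2}g_S,\qquad
|\nabla^jH_\ep|\le C_j\,\ep^2r^{2-j}.
\]
As $\ep\to0$, the space $(S,\ep^{-2}g_S)$ converges to $\R^{n-4}$, and
$\ep^{-2}H_\ep$ converges to $H$, read as a translation invariant tensor on
$\C^2\times\R^{n-4}$. We write $y=\varphi/\ep$, so that $\p_y=\ep e_3$. Fix a
large constant $R$ and a cutoff function $\zeta$ which is $1$ on $[0,1]$ and
$0$ on $[2,\infty)$. We write $\{r\le R\}$ for the compact core of $Y$. Define
an invariant metric $g=g_{\ep,a}$ on $N$ by
\[
g=\begin{cases}
g_a+\ep^{-2}g_S&(r\le R),\\
g_*+\zeta(2\ep r)K_a+(1-\zeta(r/R))H_\ep&(R\le r\le\ep^{-1}),\\
\ep^{-2}g_B&\text{elsewhere}.
\end{cases}
\]
Let $\rho$ be a smooth invariant function which lies between $1$ and $2R$ on
$\{r\le2R\}$, equals $r$ for $2R\le r\le\ep^{-1}$, and is comparable with
$\ep^{-1}$ elsewhere. The balls about the points $q\in N$ with radius a small
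multiple of $\rho(q)$ have uniformly bounded geometry after rescaling by
$\rho(q)^{-1}$. Here and below, constants do not depend on $\ep$ or on
$a\in\mathcal A$.

\begin{lemma}\label{error}
We have $|\nabla^j(\Ric(g)-\ep^2\Lambda g)|\le C_j\,\ep^2\rho^{-4-j}$.
\end{lemma}

\begin{proof}
Write $\mathcal E(g)=\Ric(g)-\ep^2\Lambda g$. On $\{r\le2R\}$ the metric
differs from $g_a+\ep^{-2}g_S$ by $O(\ep^2)$, so $\mathcal E(g)=O(\ep^2)$ there.
In the outer region $\mathcal E(g)=0$. For $2R\le r\le\ep^{-1}$ put
$K=\zeta(2\ep r)K_a$. By Taylor's formula,
\[
\mathcal E(g)=\mathcal E(g_*+H_\ep)+\big(\mathcal E(g_*+K)-\mathcal E(g_*)\big)
+O(r^{-2}\cdot r^{-4}\cdot\ep^2r^2).
\]
The first term is zero, and the second is $\Ric(g_0+K)-\ep^2\Lambda K$. Now
$\Ric(g_0+K)$ vanishes for $r\le(2\ep)^{-1}$ and is $O(r^{-6})=O(\ep^2r^{-4})$
beyond that. Derivatives are estimated in the same way.
\end{proof}

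\section{Deformations of toric data}

We now move the vectors $u_1,\dots,u_k$, keeping $u_0$, $u_{k+1}$ and $u_{k+2}$
fixed. The operation below is related to the twist construction of Swann
\cite{Sw}.

We choose the product structure on the principal part of $N$ so that $\sigma$
acts by $-1$ on the torus, and lift tensors to $P^\circ\times\ft\times F$. An
invariant $1$-form is then pulled back from $P^\circ$. An invariant symmetric
$2$-tensor has the block form
\[
h=h_P+h_\ft+f\,g_F,
\]
where $h_P$ is a tensor on $P^\circ$, $h_\ft:P^\circ\to S^2\ft^*$ and
$f:P^\circ\to\R$.

For $1\le j\le k$ choose a smooth $(T^2,\sigma)$-invariant function
$\alpha_j:Y\to\ft^*$, supported in $\{r<R\}$, such that $\alpha_j(e_3)=0$,
$\alpha_j(u_j)=1$ near $C_j$, and $\alpha_j(u_i)=0$ near the zero set of $u_i$
over $E_i$ for $i\ne j$. This is possible by a partition of unity, since
consecutive $u_i$ are linearly independent. Let
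$\delta=(\delta_1,\dots,\delta_k)\in\ft^k$ be small, where we use
$e_1,e_2,\p_y$ as the basis of $\ft$ which identifies $\ft^k$ with $(\R^3)^k$.
Let $v=u+\delta$ be the datum with $v_j=u_j+\delta_j$ for $1\le j\le k$ and
$v_j=u_j$ otherwise. The function
\[
A=\mathrm{id}+\sum_{j=1}^k\delta_j\otimes\alpha_j:N\to GL(\ft)
\]
satisfies $Au_i=v_i$ near $E_i$ for every $i$. We define the {\it twist} of $h$
to be the tensor
\[
h^\delta=h_P+h_\ft(A^{-1}\cdot\,,A^{-1}\cdot\,)+f\,g_F
\quad\text{on }P^\circ\times\ft\times F .
\]
It does not extend smoothly to $N$, but it is smooth with respect to the new
datum.

\begin{lemma}\label{twist}
\begin{enumerate}
\item Each point of $N$ has a coordinate neighborhood $O$ with a smooth
automorphism $\Psi_\delta$ of $TO$, depending smoothly on $\delta$, such that
$\Psi_0=\mathrm{id}$ and, after a constant linear change of the variable in
$\ft$, $h^\delta=(\Psi_\delta)_*h$ for all invariant $h$. It preserves invariant
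$1$-forms. It is the identity outside $\{r<R\}$, and inside this set it does
not depend on $\ep$.
\item If $v$ is regular, then $X(v)$ has a smooth structure such that the twist
of every smooth invariant metric on $N$ defines a smooth metric on $M(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the point lies over the edges $E_i$ with $i\in\mathcal J$, where
$|\mathcal J|\le2$. Complete the $u_i$, $i\in\mathcal J$, to a basis of $\ft$ by
vectors $\bar u_l$. By the slice theorem for the group generated by the torus
and $\sigma$, there are coordinates $z_i\in\C$, $t_l\in\R$ and $s$ with the
following properties: $u_i$ rotates $z_i$, $\bar u_l=\p/\p t_l$, the torus
fixes $s$, and the sets $P^\circ\times\{\theta\}\times F$ are given by keeping
$\arg z_i$ and $t_l$ constant.

Let $A_0\in GL(\ft)$ be the constant map with $A_0u_i=v_i$ for
$i\in\mathcal J$ and $A_0\bar u_l=\bar u_l$. Pulling back by $A_0$ turns
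$h^\delta$ into the twist of $h$ by $A_0^{-1}A$. Near our point this map fixes
the $u_i$, $i\in\mathcal J$, and sends $\bar u_l$ to a combination of Killing
fields with smooth coefficients. Let $\Psi_\delta$ be the identity in the
directions of $z_i$ and $s$, and let it send $\p/\p t_l$ to this smooth vector
field. This proves (1).

Suppose that $v$ is regular. Since the $v_i$, $i\in\mathcal J$, are part of a
basis of $L$, the same coordinates, with angles now taken with respect to
$v_i$ and $\bar u_l$, give charts of $X(v)$ and of $M(v)$. Under a change of
charts the functions $|z_i|^2$ and $s$ transform as they do on $N$. The angles
transform by a constant linear map, which adds to $\arg z_i$ a linear function
of the angles that do not collapse. So the changes of charts are smooth. In
these charts the twisted metric is $(\Psi_\delta)_*g$, which is smooth and
positive definite.
\end{proof}

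Let $\nabla^s$ be the symmetrized covariant derivative on $1$-forms and let
$\beta h=-\dv h+\frac12d\tr h$ be the Bianchi operator. Recall
(\cite[Chapter 1]{Bes}) that the linearization of the Ricci tensor is
\begin{equation}\label{lin}
\Ric'(h)=\tfrac12\Delta_Lh-\nabla^s\beta h,\qquad\text{and that}\qquad
2\beta\nabla^s=\nabla^*\nabla-\Ric .
\end{equation}
For a small invariant $h$ put $\tilde g=(g+h)^\delta$. We define $\Phi(h)$ to
be the invariant tensor on $N$ whose twist is
\begin{equation}\label{Phi}
\Phi(h)^\delta=\Ric(\tilde g)-\ep^2\Lambda\,\tilde g
+\nabla^s_{\tilde g}(\beta_gh).
\end{equation}
By Lemma \ref{twist}, $\Phi$ is a quasilinear second order operator on $N$ with
smooth coefficients, depending smoothly on $\delta$. For $\delta=0$ its
linearization at $h=0$ is
\[
\mathcal P=\tfrac12\Delta_L-\ep^2\Lambda .
\]

\section{The Einstein equation modulo obstructions}

For a tensor $h$ on $(N,g)$ let $\|h\|_{j,b}$ be the supremum over $q\in N$ of
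$\rho(q)^b$ times the $C^{j,1/2}$ norm of $h$ on the rescaled ball about $q$,
where $h$ is rescaled so that its pointwise norm is unchanged. Let $\mathcal X$
and $\mathcal Y$ be the Banach spaces of invariant symmetric $2$-tensors with
norms $\|\cdot\|_{2,1}$ and $\|\cdot\|_{0,3}$. Fix an invariant function
$\chi\ge0$ on $Y$, supported in $\{r<R\}$ and equal to $1$ on the spheres
$C_j$. Define $\pi h\in\fa$ by
\[
\la\pi h,c\ra=\int_Y\chi\,\la h,o_c\ra\qquad(c\in\fa),
\]
using the metric $g_a$. By (\ref{period}), $c\mapsto\pi o_c$ is an automorphism
of $\fa$.

\begin{proposition}\label{linear}
The following hold for all small $\ep$.
\begin{enumerate}
\item The map $(h,c)\mapsto(\mathcal Ph+\chi o_c,\pi h)$ is an isomorphism
$\mathcal X\times\fa\to\mathcal Y\times\fa$ with uniformly bounded inverse.
\item Invariant $1$-forms satisfy
$\|\xi\|_{2,1}\le C\|(\nabla^*\nabla-\Ric)\xi\|_{0,3}$.
\end{enumerate}
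\end{proposition}

\begin{proof}
The operator $\mathcal P$ is elliptic, self-adjoint and commutes with $G$. So
the map in (1) has index zero, and it suffices to prove the estimate. If it
fails, there are $\ep_i\to0$, parameters converging to some $a\in\mathcal A$,
and $(h_i,c_i)$ with $\|h_i\|_{2,1}+|c_i|=1$ whose images tend to zero. We pass
to subsequences freely.

On bounded regions the $h_i$ converge to a tensor $h$ on $Y\times\R^{n-4}$,
invariant under $T^2$ and translations, with $|h|=O(r^{-1})$ and
\[
\tfrac12\mathcal Lh+\chi o_c=0,\qquad\pi h=0,\qquad c=\lim c_i .
\]
Pair the first equation with $o_c$. Since $o_c=O(r^{-4})$ there is no boundary
term, and we get $c=0$. Then Lemma \ref{kerY} and $\pi h=0$ give $h=0$. By the
Schauder estimates there are therefore points $q_i$ with $\rho(q_i)\to\infty$
at which $\rho|h_i|$ is bounded below by a positive constant.

If $\ep_i\rho(q_i)\to0$, we rescale by $\rho(q_i)^{-1}$. The tensors
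$\rho(q_i)h_i$ then converge to a non-zero translation invariant tensor on
$(\C^2\setminus0)\times\R^{n-4}$, whose components are harmonic and bounded by
$C/r$. But a harmonic function on $\R^4\setminus0$ bounded by $C/r$ extends
across the origin and so is zero.

Otherwise we rescale by $\ep_i$. The tensors $\ep_i^{-1}h_i$ converge to a
non-zero solution of $\mathcal Lh=0$ on $B\setminus S$ with $|h|\le C/r$. As $S$
has codimension four, $h$ is a weak solution on $B$, hence a smooth one. This
contradicts Lemma \ref{kerB} and proves (1).

The proof of (2) uses the same three limits. In the first, a decaying $1$-form
with $\nabla^*\nabla\xi=0$ vanishes by the maximum principle. In the third we
use the second assertion of Lemma \ref{kerB}.
\end{proof}

We take the deformation of the datum to be of order $\ep^2$. Put
\[
\hat\delta^0_j=j(k+1-j)\,u_j\qquad(1\le j\le k),
\]
and let $\mathcal D\subset(\R^3)^k$ be the closed unit ball about
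$\hat\delta^0$.

\begin{proposition}\label{solve}
Let $\ep$ be small, $a\in\mathcal A$, $\hat\delta\in\mathcal D$ and
$\delta=\ep^2\hat\delta$. There is a solution $(h,c)\in\mathcal X\times\fa$ of
\begin{equation}\label{mod}
\Phi(h)+\chi o_c=0,\qquad\pi h=0,\qquad\|h\|_{2,1}+|c|\le C\ep^2,
\end{equation}
depending continuously on $(a,\hat\delta)$. If $c=0$, then $h$ is smooth and
$\tilde g=(g+h)^\delta$ satisfies $\Ric(\tilde g)=\ep^2\Lambda\tilde g$.
\end{proposition}

\begin{proof}
Write $\Phi(h)=\Phi(0)+\mathcal Ph+\mathcal R(h)$. By Lemmas \ref{error} and
\ref{twist} we have $\|\Phi(0)\|_{0,3}\le C\ep^2$. On each rescaled ball,
$\Phi$ is $\rho^{-2}$ times a quasilinear operator with uniformly bounded
coefficients. Since $\rho\ge1$, it follows that for small $h,h'$
\[
\|\mathcal R(h)-\mathcal R(h')\|_{0,3}
\le C\big(|\delta|+\|h\|_{2,1}+\|h'\|_{2,1}\big)\|h-h'\|_{2,1},
\qquad\mathcal R(0)=0 .
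\]
Proposition \ref{linear} (1) and the contraction principle give the solution
and its continuous dependence on the parameters.

Suppose that $c=0$. In the charts of Lemma \ref{twist} the equation $\Phi(h)=0$
is elliptic, so $h$ is smooth. Apply $\beta_{\tilde g}$ to (\ref{Phi}). By the
contracted Bianchi identity and (\ref{lin}), the invariant $1$-form
$\xi=\beta_gh$ is annihilated by the operator $\nabla^*\nabla-\Ric$ of
$\tilde g$. By Lemma \ref{twist}, this operator differs from that of $g$ by
$O(\|h\|_{2,1}+|\delta|)=O(\ep^2)$ in the operator norm from $\|\cdot\|_{2,1}$
to $\|\cdot\|_{0,3}$. So $\xi=0$ by Proposition \ref{linear} (2), and
(\ref{Phi}) becomes the Einstein equation.
\end{proof}

\section{The obstruction as an integral invariant}

With $c$ as in Proposition \ref{solve}, we define
\[
I_\ep(a,\hat\delta)=-\ep^{-2}\,\pi o_c\in\fa .
\]
It vanishes exactly when $c=0$. We now compute its limit as $\ep\to0$.

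On bounded regions of $Y\times\R^{n-4}$ the tensors $\ep^{-2}\Phi(0)$ converge
smoothly to
\begin{equation}\label{E0}
\Phi_0=\Ric'(\tilde H)+\Phi_{\hat\delta}-\Lambda g_a+\Phi_S,\qquad
\tilde H=(1-\zeta(r/R))H .
\end{equation}
Here $\Phi_S$ is a constant tensor on $\R^{n-4}$, coming from
$\Ric(g_S)-\Lambda g_S$, and $\Phi_{\hat\delta}$ is the first variation of the
Ricci tensor under the twist. The latter is smooth, compactly supported and
linear in $\hat\delta$. By Lemma \ref{error}, $\Phi_0=O(r^{-4})$. So we can
define $I_0(a,\hat\delta)\in\fa$ by
\[
\la I_0(a,\hat\delta),c\ra=\int_Y\la\Phi_0,o_c\ra\qquad(c\in\fa),
\]
and $I_0$ is continuous.

\begin{lemma}\label{limit}
$I_\ep$ converges to $I_0$ uniformly on $\mathcal A\times\mathcal D$.
\end{lemma}

\begin{proof}
Let $\ep_i\to0$ and let the parameters converge to $(a,\hat\delta)$. By
(\ref{mod}), a subsequence of $\ep_i^{-2}(h_i,c_i)$ converges on bounded
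regions to some $(\hat h,\hat c)$ with $\hat h=O(r^{-1})$ and
$\nabla\hat h=O(r^{-2})$. As $\|\mathcal R(h_i)\|_{0,3}=O(\ep_i^4)$, the limit
satisfies
\[
\Phi_0+\tfrac12\mathcal L\hat h+\chi o_{\hat c}=0 .
\]
Pairing with $o_c$ for every $c\in\fa$ gives
$-\pi o_{\hat c}=I_0(a,\hat\delta)$. The left hand side is the limit of
$I_{\ep_i}$ along the subsequence.
\end{proof}

We need the value of $I_0$ only for deformations which change the lengths of
the $u_j$.

\begin{proposition}\label{formula}
Let $\hat\delta_j=b_ju_j$ for $1\le j\le k$, and put $b_0=b_{k+1}=0$. Then
\[
\la I_0(a,\hat\delta),c\ra=8\pi^2\sum_{i=0}^kc_i\,(b_i-b_{i+1}-2a_i).
\]
\end{proposition}

\begin{proof}
Write $o=o_c$. It is trace free and tangent to $Y$, so the last two terms of
(\ref{E0}) do not contribute. Let $h$ be a translation invariant tensor which
is smooth over a compact domain $D\subset Y$ with outer normal $\nu$. Since
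$\mathcal Lo=0$ and $\dv o=0$, (\ref{lin}) gives
\begin{equation}\label{green}
\begin{gathered}
\int_D\la\Ric'(h),o\ra=\int_{\p D}\Theta(h),\\
\Theta(h)=\tfrac12\la h,\nabla_\nu o\ra-\tfrac12\la\nabla_\nu h,o\ra
+o\big(\dv h-\tfrac12d\tr h,\ \nu\big).
\end{gathered}
\end{equation}

We first take $h=\tilde H$ and $D=\{r\le t\}$ with $t\to\infty$. In the limit,
$g_a$ may be replaced by $g_0$ and $o$ by its leading term (\ref{asym}), which
is a multiple of $o_\infty=r^{-4}(2\Pi-g_0)$. Let $\tr_0$ and $\tr_S$ be the
traces over $\C^2$ and $\R^{n-4}$, and let
$e=J\p_r=(\pm\p_{\theta_1}\pm\p_{\theta_2})/r$. The tensor $H$ is homogeneous
of degree two and $H(\p_r,\cdot)=0$. Hence
\[
\la H,o_\infty\ra=\frac{2H(e,e)-\tr_0H}{r^4},\qquad
(\dv H)(\p_r)=-\frac{\tr_0H}r,\qquad
\p_r\tr H=\frac{2(\tr_0H+\tr_SH)}r .
\]
With $o_\infty$ in place of $o$, the first two terms of $\Theta(H)$ add up to
$-3\la H,o_\infty\ra/r$, and so
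\[
\Theta(H)=r^{-5}\big(-6H(e,e)+\tr_0H-\tr_SH\big).
\]
We average over the unit sphere of $\C^2$, where $r_i^2$ has mean $1/2$ and
$r_i^4$ has mean $1/3$. By (\ref{H}) the mean of the bracket is $2-1+1=2$ for
$n=5$, and for $n\ge6$ it is
\[
\frac{2(1+\kappa)}3-\frac{1+\kappa}6+\frac{1+(n-5)\kappa}2
=1+\frac{(n-4)\kappa}2=2 .
\]
The volume of $S^3/\Gamma$ is $2\pi^2/(k+1)$. Therefore
\begin{equation}\label{part1}
\int_Y\la\Ric'(\tilde H),o\ra
=-4(k+1)\la a,c\ra\cdot\frac{2\pi^2}{k+1}\cdot2=-16\pi^2\la a,c\ra .
\end{equation}

Next we treat $\Phi_{\hat\delta}$. By linearity we may assume that only one
$b_j$ is non-zero. Regard $\alpha_j$ as a $1$-form on the principal part. The
first variation of the twisted metric is
\[
h=-b_j\,(\alpha_j\otimes u_j^\flat+u_j^\flat\otimes\alpha_j),
\]
and $\Phi_{\hat\delta}=\Ric'(h)$ on the principal part. The tensor $h$ has
compact support and is smooth outside $C_j$. Near $C_j$ the $1$-form
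$\alpha_j-u_j^\flat/|u_j|^2$ is smooth. Indeed, in the charts of Lemma
\ref{twist} the terms $d\arg z_j$ cancel, the functions $g_a(u_j,\bar u_l)$ are
divisible by $|z_j|^2$, and at a vertex $g_a(u_j,u_i)$ is divisible by
$|z_j|^2|z_i|^2$. Thus, near $C_j$,
\[
h=-2b_j\,Q+(\text{a smooth tensor}),\qquad
Q=\frac{u_j^\flat\otimes u_j^\flat}{|u_j|^2}.
\]
Let $t$ be the distance from $C_j$. We apply (\ref{green}) outside a thin tube,
on whose boundary $\nu=-\p_t$. The tensors $Q$ and $\nabla_{\p_t}Q$ are bounded
and $\tr Q=1$. As $u_j$ is a Killing field,
\[
\dv Q=-d\log|u_j|=-\frac{dt}t+O(1).
\]
So $\Theta(Q)=t^{-1}o(\p_t,\p_t)+O(1)$, and its integral over the boundary of
the tube tends to $\pi\int_{C_j}\tr_No$. The smooth part of $h$ contributes
nothing in the limit. By (\ref{period}), and summing over $j$,
\begin{equation}\label{part2}
\int_Y\la\Phi_{\hat\delta},o\ra=8\pi^2\sum_{j=1}^kb_j(c_j-c_{j-1})
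=8\pi^2\sum_{i=0}^kc_i(b_i-b_{i+1}).
\end{equation}
The proposition is the sum of (\ref{part1}) and (\ref{part2}).
\end{proof}

For $b=0$ the invariant is $-16\pi^2a$, which never vanishes. This is the
analogue of Biquard's obstruction. For general $b$ its vanishing determines
the positions $a_i$, and hence the areas of the spheres $C_j$, from the datum.

\section{Einstein metrics on toric manifolds}

\begin{proof}[Proof of Theorem \ref{thm1}]
For $b_j=j(k+1-j)$ we have $b_i-b_{i+1}=2i-k=2a_i^0$. So Proposition
\ref{formula} gives
\[
I_0(a,\hat\delta^0)=-16\pi^2(a-a^0).
\]
By Lemma \ref{limit} and the continuity of $I_0$, there are an open
neighborhood $\mathcal D'\subset\mathcal D$ of $\hat\delta^0$ and a small
$\ep>0$, which we now fix, such that
\[
\la I_\ep(a,\hat\delta),a-a^0\ra<0\qquad
\text{for all }a\in\p\mathcal A,\ \hat\delta\in\mathcal D' .
\]
By Brouwer's theorem, for each $\hat\delta\in\mathcal D'$ there is
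$a\in\mathcal A$ with $I_\ep(a,\hat\delta)=0$. Proposition \ref{solve} then
gives a smooth invariant metric $g+h$ on $N$ whose twist by
$\delta=\ep^2\hat\delta$ is Einstein with constant $\ep^2\Lambda$. Put
\[
\mathcal C=\{\,U(u+\ep^2\hat\delta)\ |\ U\in GL(\ft),\
\hat\delta\in\mathcal D'\,\}.
\]
This set is open in $\ft^{k+3}$, because the three vectors that we did not move
form a basis of $\ft$. If $v=U(u+\delta)\in\mathcal C$ is regular, then so is
$u+\delta$. By Lemma \ref{twist} (2) the twisted metric is a smooth Einstein
metric on $M(u+\delta)=M(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $v'$ be the datum $(e_1,e_2,e_3,e_2,e_3,\dots)$ in the spin case. In the
non-spin case we replace its fourth entry by $e_1+e_2$. Both data are regular
with lattice $\Z^3$. The first satisfies the condition of Proposition
\ref{top} and the second does not.

By Lemma \ref{arith} below there are an integral $v''\in\mathcal C$ and an
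integer $d>0$ such that $v(j)=v'+2dj\,v''$ is regular with lattice $\Z^3$ for
every $j$. Since $\mathcal C$ is an open cone, $v(j)\in\mathcal C$ for large
$j$. Since $v(j)\equiv v'\bmod2$, Proposition \ref{top} shows that $M(v(j))$ is
$M_{n,k}$ in the first case and $M'_{n,k}$ in the second. By Theorem \ref{thm1}
it has an Einstein metric, which we scale by the fixed factor $\ep^2\Lambda$ to
get $g_j$.

As $\ep$ is fixed, the estimate in (\ref{mod}) bounds the curvature of $g_j$
independently of $j$. Write $v(j)=U_j(u+\delta)$, where $\delta$ depends on
$j$. The columns of $U_j$ are $v_0(j)$, $v_{k+1}(j)$ and $v_{k+2}(j)$, so
$|\det U_j|$ grows like $j^3$. The datum $u+\delta$ generates the lattice
$U_j^{-1}\Z^3$. The volume of $g_j$ is the covolume of this lattice times an
integral over $P\times F$ which is bounded independently of $j$. So it is
$O(j^{-3})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
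By \cite{Sm} and \cite{Bar}, a manifold as in (1) is $S^5$, $M_{5,k}$ or
$M'_{5,k}$. By Oh's classification \cite{Oh}, a manifold as in (2) is
$S^3\times S^3$, $M_{6,k}$ or $M'_{6,k}$. The standard metrics and Theorem
\ref{thm2} cover all cases. Finally $b_2(M_{6,k})=k$ and $b_3(M_{6,k})=2k+2$.
\end{proof}

\begin{remark}
For large $j$ the holonomy group of $g_j$ is $SO(n)$. Indeed, all cup products
of classes of positive degree vanish below the top degree, and $b_4=0$ for
$n\ge8$. This excludes K\"ahler and quaternionic K\"ahler metrics, and it
excludes Riemannian products other than the standard $S^2\times S^3$. That
product and the finitely many irreducible symmetric spaces of dimension $n$
are excluded by the volume. The claim now follows from Berger's theorem.
\end{remark}

\section{Appendix}

The following lemma is a case of strong approximation for the complement of a
subset of codimension two in affine space; compare \cite{CX}. We include the
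short proof. It is here that the rank of the torus has to be at least three.

\begin{lemma}\label{arith}
Let $v'$ be a regular datum with lattice $\Z^3$, and let
$\mathcal C\subset(\R^3)^{k+3}$ be a non-empty open cone. Then there are an
integral $v''\in\mathcal C$ and an integer $d>0$ such that $v'+tv''$ is regular
with lattice $\Z^3$ for all $t\in d\Z$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the algebraic set, defined over $\Z$ by products of minors, of
the tuples in which two cyclically consecutive vectors are linearly dependent
or the $k+3$ vectors together have rank at most two. An integral tuple is
regular with lattice $\Z^3$ if and only if its reduction modulo every prime
lies outside $\Sigma$. Over $\C$ the two kinds of condition have codimension
$2$ and $k+1\ge2$.

Since $v'\notin\Sigma$, the directions $v''$ for which the complex line
$v'+\C v''$ meets $\Sigma$ lie in a proper algebraic subset. The integral
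points of $\mathcal C$ are Zariski dense, so we can choose one of them, $v''$,
for which the line misses $\Sigma$. The equations of $\Sigma$ restrict on this
line to polynomials in $\Z[t]$ with no common complex root. The ideal they
generate therefore contains an integer $d>0$.

Let $t\in d\Z$ and let $p$ be a prime. If $p$ does not divide $d$, these
polynomials have no common root modulo $p$. If $p$ divides $d$, then
$v'+tv''\equiv v'\bmod p$. In both cases the reduction of $v'+tv''$ lies
outside $\Sigma$.
\end{proof}

\end{document}
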